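\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\def\G{{\sf G}}
\def\wG{\widehat{\sf G}}
\def\sH{{\sf H}}
\def\sK{{\sf K}}
\def\sN{{\sf N}}
\def\R{\mathbb R}
\def\W{\mathcal W}
\def\Po{{\sf Po}}
\def\Sch{{\sf Sch}}
\def\Fq{{\mathcal F^q}}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Sharp constants for Weyl systems, Wigner transforms\\ and Fourier transforms on locally compact groups}
\author{Claude}
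\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\G$ be a unimodular type I second countable group of noncompact dimension $n$. Let $1<p<2$, $q=p'$ and $B_p=p^{1/2p}q^{-1/2q}$. We show that the quantization by the Weyl system of M\u antoiu and Ruzhansky has norm $B_p^{2n}$ from the non-commutative $L^p$-space over $\wG\times\G$ to the Schatten class of order $q$, and that the Fourier--Wigner transform has norm $(2/q)^{n/q}$. The Hausdorff--Young constant is $B_p^n$, also without the type I and unimodularity assumptions. The only groups excluded are among those whose semisimple part has infinite centre and a Hermitian factor of tube type. For these we obtain two-sided bounds, and the exact norms for even $q$. We also prove that the local Hausdorff--Young constant of every Lie group is the Euclidean one, which answers a question of Cowling, Martini, M\"uller and Parcet.
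\end{abstract}

\tableofcontents

\section{Introduction}

Let $\G$ be an {\it admissible} locally compact group, that is, a second countable unimodular group of type I. Let $\wG$ be its unitary dual and $\widehat\Gamma=\wG\times\G$. To each measurable map $\tau:\G\to\G$, M\u antoiu and Ruzhansky \cite{MR} attach a Weyl system $W^\tau(\xi,x)$, its coefficients $\W^\tau_{u,v}$ (the Fourier--Wigner transform) and its integrated form
\[
\Po^\tau(\mathfrak a)=\int_\G\int_{\wG}\Tr_\xi\big[\mathfrak a(\xi,x)W^\tau(\xi,x)^*\big]\,d\xi\,dx .
\]
After a Fourier transformation of the symbol, $\Po^\tau$ becomes their pseudo-differential calculus. Their basic theorem \cite[Th.~3.8]{MR} says that it is a unitary map onto the Hilbert--Schmidt operators. By interpolation they deduce \cite[Prop.~3.16, Cor.~3.18]{MR} that, for $1\le p\le2$ and $q=p'$,
\begin{equation}\label{old}
\|\Po^\tau(\mathfrak a)\|_{\mathbb B^q[L^2(\G)]}\le\|\mathfrak a\|_{\mathscr B^{p,p}(\widehat\Gamma)},\qquad
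\|\W^\tau_{u,v}\|_{\mathscr B^{q,q}(\widehat\Gamma)}\le\|u\|_2\|v\|_2 .
\end{equation}
We look for the best constants in \eqref{old}. They are tied to the best constant $A_p(\G)$ in the Hausdorff--Young inequality $\|\widehat f\|_q\le A_p(\G)\|f\|_p$, so we treat the three problems together.

\medskip
For $\G=\R^n$ the answers are known. Babenko and Beckner \cite{Be} found $A_p(\R^n)=B_p^n$, and Lieb \cite{Li} found the constant $(2/q)^{n/q}$ for the Fourier--Wigner transform; see \cite{Ni} for Abelian groups. The constant $B_p^{2n}$ for $\Po^\tau$ is due to Klein and Russo \cite{KR} for even $q$, and to Qiu and Xiong \cite{QX} for all $q$.

For non-Abelian groups the literature concerns $A_p(\G)$. Compact extensions are studied in \cite{BI}. Qiu and Xiong settled the Heisenberg and affine groups. Wu and Yang \cite{WY1} then settled the simply connected completely solvable groups and the connected semisimple groups with finite centre; this is the closest earlier work. In \cite{WY2} they found the sharp Young constant of every second countable group, which yields $A_p(\G)$ for even $q$.

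Cowling, Martini, M\"uller and Parcet \cite{CMMP} considered functions supported in shrinking neighbourhoods of the unit of a Lie group. They proved that the resulting local constant is at least $B_p^{\dim\G}$ and asked whether equality always holds. Equality was known for even $q$ by \cite{BBBCF}, and for central functions on compact groups by \cite{CMMP}.

\medskip
Our answers involve the noncompact dimension $n(\G)$ and a defect $t(\G)$, both defined in Subsection \ref{integers}. The defect vanishes for all amenable groups, for all linear Lie groups, and whenever the semisimple part has finite centre or has no Hermitian factor of tube type. We prove the following.
\begin{itemize}
\item If $\G$ is admissible and $t(\G)=0$, the best constants in \eqref{old} are $B_p^{2n(\G)}$ and $(2/q)^{n(\G)/q}$, for every $p$ and $\tau$ (Theorem \ref{main}).
\item If $\G$ is any second countable group with $t(\G)=0$, then $A_p(\G)=B_p^{n(\G)}$ (Theorem \ref{fourier}). This contains both main theorems of \cite{WY1}. It also covers all solvable Lie groups, the Poincar\'e and Galilei groups, and simple groups with infinite centre such as the universal cover of ${\rm SU}(2,1)$.
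\item If $t(\G)>0$, each constant lies between the stated value and the one with $n(\G)-t(\G)$ in place of $n(\G)$. For even $q$, the stated values hold on all admissible groups (Corollary \ref{even}).
\item On every Lie group the local Hausdorff--Young constant is $B_p^{\dim\G}$ (Theorem \ref{local}). On every admissible Lie group the local Fourier--Wigner constant is $(2/q)^{\dim\G/q}$ (Corollary \ref{locallieb}).
\end{itemize}
We do not determine the global constants when $t(\G)>0$ and $q$ is not even; see Remark \ref{open}.

\medskip
The analytic input is the Hessian inequality of Qiu and Xiong and their Gaussian flow, which is related to the flow of Beckner and Janson \cite{Ja}. We need these only for matrices, and we include their proofs. We apply them to integral kernels in the Schr\"odinger representation. There the ordinary trace is available, even on non-unimodular subgroups, and every real function generates a group of isometries. The second fact lets us localise in exponential coordinates on groups with no characters, such as ${\rm SU}(2)$.

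\section{Framework}

This section fixes the notation and introduces the group invariants that appear in the results.

\subsection{General}

All groups are locally compact and second countable. We write $dx$ for a left Haar measure and $|F|$ for the measure of a set. The modular function is defined by $|Fx|=\Delta(x)|F|$, and $d_rx=\Delta(x)^{-1}dx$ is a right Haar measure. The left regular representation is $\lambda$, and $M_b$ is multiplication by $b$. None of the constants studied here depends on the normalisation of $dx$.

Throughout, $1<p<2$, $1/p+1/q=1$, and $B_r=r^{1/2r}(r')^{-1/2r'}$ for $1<r<\infty$. For an operator, $\|T\|_q$ is the norm of the Schatten class $\mathbb B^q$. On $\R^d$ we use the Fourier transform with kernel $e^{-2\pi ix\cdot\xi}$. Then $\|\widehat f\|_q\le B_p^d\|f\|_p$, with equality for real Gaussians \cite{Be}.

{\it Interpolation} means complex interpolation, with parameter $2/q$, between the cases $(p,q)=(1,\infty)$ and $(p,q)=(2,2)$. We apply it to mixed-norm Lebesgue spaces with values in Schatten classes \cite{BL,PX}. We also use a weighted form. Suppose that a linear map is estimated by a norm of $A$ in the first case and by a norm of $AM_w^{1/2}$ in the second, where $w>0$ is bounded above and away from zero. Then it is estimated by the intermediate norm of $AM_w^{1/q}$. This follows from Stein's theorem, applied to $A\mapsto AM_w^{-z/2}$.

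Let $\sH$ be a closed subgroup of $\G$ and $\Omega=\sH\backslash\G$. There are a locally bounded Borel section $\sigma:\Omega\to\G$ and a measure $d\omega$ such that
\begin{equation}\label{coset}
\int_\G f(x)\,dx=\int_\Omega\int_\sH f(h\sigma(\omega))\,dh\,d\omega .
\end{equation}
In these coordinates $L^2(\G)=L^2(\Omega;L^2(\sH))$, and $\lambda|_\sH$ acts in each fibre as $\lambda_\sH$.

\subsection{The Fourier transform and the Weyl system}

For any group, let $\|f\|_\Fq$ be the norm of $[\lambda(\G)'',L^2(\G)]_{2/q}$, where $f$ is identified with $\lambda(f)$. This is the $L^q$-norm of the Fourier transform in the sense of Kunze and Terp; see \cite[Sect.~2]{CMMP}. Set
\[
A_p(\G):=\sup_{0\ne f\in\mathcal C_{\rm c}(\G)}\|f\|_\Fq/\|f\|_p\le1 .
\]
Left translations preserve $\|\cdot\|_\Fq$. Since $\|\lambda(f)M_b\|_2=\|f\|_2\|b\|_{L^2(d_r)}$, bilinear interpolation gives the Kato--Seiler--Simon inequality
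\begin{equation}\label{kss}
\|\lambda(f)M_b\|_q\le\|f\|_\Fq\,\|b\|_{L^q(d_r)} .
\end{equation}
It holds, with the same proof, when $b$ takes values in $\mathbb B^q$.

Now let $\G$ be admissible, with Plancherel measure $d\xi$, and let $\widehat f(\xi)=(\mathscr Ff)(\xi)=\int f(x)\xi(x)^*dx$. As in \cite{MR}, the space $\mathscr B^r(\wG)$ has norm $(\int\|\beta(\xi)\|_r^r\,d\xi)^{1/r}$, and $\mathscr B^{r,r}(\widehat\Gamma)=L^r(\G;\mathscr B^r(\wG))$. Plancherel's theorem gives $\|f\|_\Fq=\|\widehat f\|_{\mathscr B^q}$, and by duality
\begin{equation}\label{dual}
\|\mathscr F^{-1}\beta\|_q\le A_p(\G)\|\beta\|_{\mathscr B^p}.
\end{equation}
The objects in \eqref{old} are given by
\begin{equation}\label{defW}
\W^\tau_{u,v}(\xi,x)=\xi(\tau(x))\,\mathscr F\big[v\,\overline{u(\cdot\,x^{-1})}\big](\xi),\qquad
\<\Po^\tau(\mathfrak a)u,v\>=\<\mathfrak a,\W^\tau_{u,v}\>_{\mathscr B^{2,2}}.
\end{equation}
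We denote the best constants in \eqref{old} by $\|\Po^\tau\|_{p\to q}$ and $\|\W^\tau\|_{2,2\to q}$. They do not depend on $\tau$, because $\xi(\tau(x))$ is unitary.

\subsection{Noncompact dimension and defect}\label{integers}

By the Gleason--Yamabe theorem, $\G$ has an open subgroup $\G_1$ with a compact normal subgroup ${\sf C}$ such that ${\sf L}=\G_1/{\sf C}$ is a connected Lie group. We fix such a pair. The {\it noncompact dimension} $n(\G)$ is the codimension in ${\sf L}$ of a maximal compact subgroup; it does not depend on the choices \cite{JTZ}. For a closed connected normal subgroup $\sN$ of a connected Lie group ${\sf L}$ one has $n({\sf L})=n(\sN)+n({\sf L}/\sN)$ \cite{Iw}.

Let ${\sf R}$ be the radical of ${\sf L}$. We call ${\sf Q}={\sf L}/{\sf R}$ the {\it semisimple part}. Take an Iwasawa decomposition ${\sf Q}=\sK_{\sf Q}{\sf A}\sN_{\sf Q}$ \cite{Kn}. The group $\sK_{\sf Q}$ is connected and has a compact Lie algebra $\mathfrak k$. Hence $\sK_{\sf Q}=\sK_c\times\R^h$, where $\sK_c$ is a maximal compact subgroup of ${\sf Q}$. Let $\mathfrak k_c$ be the Lie algebra of $\sK_c$, and $\mathfrak m$ the centraliser of ${\sf A}$ in $\mathfrak k$.

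\begin{Definition}
The {\it defect} of $\G$ is $t(\G):=\dim\mathfrak k/(\mathfrak m+\mathfrak k_c)$. A {\it flag of length $r$} in a group is a chain of closed subgroups $\sH_0\subset\dots\subset\sH_r$, together with continuous surjective homomorphisms $\chi_j:\sH_j\to\R$ such that $\chi_j$ vanishes on $\sH_{j-1}$ for $1\le j\le r$.
\end{Definition}

\begin{Lemma}\label{flag}
The group $\G$ has a closed amenable subgroup which contains a flag of length $n(\G)-t(\G)$.
\end{Lemma}

\begin{proof}
A flag in a closed normal subgroup and a flag in the quotient can be concatenated. A connected solvable Lie group ${\sf S}$ therefore has a flag of length $n({\sf S})$. Indeed, this is clear for $\R^a\times\mathbb T^b$, and it follows in general by induction, using the closure of the commutator subgroup and the additivity of $n$.

Let ${\sf M}_0$ be the identity component of the centraliser of ${\sf A}$ in $\sK_{\sf Q}$. It is amenable, and its projection to $\R^h$ is a subspace of dimension $h-t(\G)$. So the closed amenable subgroup ${\sf M}_0\ltimes{\sf A}\sN_{\sf Q}$ has a flag of length $\dim{\sf A}\sN_{\sf Q}+h-t(\G)=n({\sf Q})-t(\G)$. Its preimage in ${\sf L}$ is amenable and has a flag of length $n({\sf R})+n({\sf Q})-t(\G)=n(\G)-t(\G)$. The same holds for its preimage in $\G_1$.
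\end{proof}

\begin{Example}\label{examples}
If ${\sf Q}$ has finite centre, then $h=0$ and $t(\G)=0$. This covers all amenable groups, for which ${\sf Q}$ is compact, and all linear Lie groups. For instance, the Poincar\'e group has $n=7$ and $t=0$.

In general, $t(\G)$ is at most the number of simple factors of ${\sf Q}$ that are Hermitian of tube type. Since $[\mathfrak k,\mathfrak k]\subset\mathfrak k_c$, it suffices to check that $\mathfrak k=\mathfrak m+[\mathfrak k,\mathfrak k]$ for every other simple factor. In the non-Hermitian case $\mathfrak k=[\mathfrak k,\mathfrak k]$. In the Hermitian case $[\mathfrak k,\mathfrak k]=Z^\perp$, where $Z$ is the central element of $\mathfrak k$ defining the complex structure. Let $H_j$ be the coroots of the Harish-Chandra strongly orthogonal roots used to construct ${\sf A}$, and put $Z'=Z-\frac i2\sum_jH_j$. These roots vanish on $Z'$, so $Z'\in\mathfrak m$ and $\<Z',Z\>=\<Z',Z'\>$. Finally, $Z'=0$ exactly in the tube case \cite{KW}.

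Thus the universal cover of ${\rm SU}(2,1)$ has $n=5$ and $t=0$. That of ${\rm SL}_2(\R)$ has $n=3$ and $t=1$.
\end{Example}

\section{Schatten estimates for integral operators}\label{upper}

We first obtain a factor $B_p$ for operator-valued kernels on the line. We then gain one such factor at each step of a flag, and transfer the result to convolution operators.

\subsection{Gaussian localisation}

The next lemma and the flow used after it are due to Qiu and Xiong \cite{QX}. We write $\Psi'[Z]$ and $\Psi''[Z]$ for the first two derivatives of $t\mapsto\Psi(Y+tZ)$ at $t=0$, with $t$ real.

\begin{Lemma}\label{hessian}
The function $\Psi(Y)=\|Y\|_q^p$ is of class $\mathcal C^2$ on the non-zero square matrices, and $\Psi''[Z]\ge(p-1)\Psi''[iZ]$ for every matrix $Z$.
\end{Lemma}

\begin{proof}
Let $\Phi(Y)=\|Y\|_q^q/q$. It equals $\Tr|\widetilde Y|^q/2q$, where $\widetilde Y=\left(\begin{smallmatrix}0&Y\\Y^*&0\end{smallmatrix}\right)$, so it is $\mathcal C^2$ because $q>2$. By homogeneity and the singular value decomposition we may take $Y={\rm diag}(a_j)$ with $a_j\ge0$ and $\sum a_j^q=1$. Write $Z=S+iT$ with $S,T$ Hermitian. The Daleckii--Krein formula \cite[Th.~V.3.3]{Bh}, applied to $\widetilde Y$, gives
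\[
\Phi'[Z]=\sum_ja_j^{q-1}S_{jj},\qquad\Phi''[Z]=\sum_{j,k}\big(\alpha_{jk}|S_{jk}|^2+\beta_{jk}|T_{jk}|^2\big),
\]
where
\[
\alpha_{jk}=\frac{a_j^{q-1}-a_k^{q-1}}{a_j-a_k},\qquad\beta_{jk}=\frac{a_j^{q-1}+a_k^{q-1}}{a_j+a_k}
\]
are extended by continuity. If $a_j/a_k=e^{2t}$, then $\alpha_{jk}/\beta_{jk}=\tanh((q-1)t)/\tanh t$. Hence $\beta_{jk}\le\alpha_{jk}\le(q-1)\beta_{jk}$. Passing from $Z$ to $iZ$ exchanges $|S_{jk}|$ and $|T_{jk}|$. As $(p-1)(q-1)=1$, every term of $\Phi''[Z]-(p-1)\Phi''[iZ]$ is non-negative. Keeping only the terms $S_{jj}^2$ and using the Cauchy--Schwarz inequality, we get
\[
\Phi''[Z]-(p-1)\Phi''[iZ]\ge(q-p)\sum_ja_j^{q-2}S_{jj}^2\ge(q-p)\Phi'[Z]^2 .
\]
Since $\Psi''=p\big(\Phi''-(q-p)(\Phi')^2\big)$ at $Y$, the claim follows.
\end{proof}

Let $\gamma_\varepsilon>0$ be the function on $\R^d$ such that $\gamma_\varepsilon^p$ is the centred normal density with covariance $\varepsilon^2{\rm Id}$. We identify integral kernels with their operators.

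\begin{Proposition}\label{localisation}
Let $X$ be a $\sigma$-finite measure space, $K\in L^2(X\times X)$, and let $\phi:X\to\R^d$ be bounded and measurable. Put $K_s(y,x)=K(y,x)\gamma_\varepsilon(\phi(y)-\phi(x)-s)$. Then, for every $\varepsilon>0$,
\[
\|K\|_q^p\le\int_{\R^d}\|K_s\|_q^p\,ds .
\]
\end{Proposition}

\begin{proof}
Treating one coordinate at a time, we may assume $d=1$. Since $\|\cdot\|_q\le\|\cdot\|_2$, both sides are continuous under approximation of $K$ in $L^2$ and uniform approximation of $\phi$. Using simple functions, we reduce to a non-zero matrix $(K_{jk})$ and real numbers $\phi_j$.

Let $d_{jk}=\phi_j-\phi_k$, let $(DY)_{jk}=d_{jk}Y_{jk}$, and set
\[
Y(t,s)_{jk}=K_{jk}\exp\big(sd_{jk}-\tfrac12ptd_{jk}^2\big),\qquad U(t,s)=\Psi(Y(t,s)).
\]
The map $e^{i\theta D}$ is a unitary conjugation, so $\Psi(e^{i\theta D}Y)$ is constant in $\theta\in\R$. Differentiating twice gives $\Psi''[iDY]=\Psi'[D^2Y]$. By Lemma \ref{hessian},
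\[
2\partial_tU+\partial_s^2U=\Psi''[DY]-(p-1)\Psi'[D^2Y]\ge0 .
\]
The function $U$ and these derivatives grow at most exponentially in $s$. Hence the average $(2\pi t)^{-1/2}\int U(t,s)e^{-s^2/2t}ds$ is non-decreasing in $t$, and it tends to $\|K\|_q^p$ as $t\downarrow0$. Move the Gaussian inside the norm, using
\[
e^{-s^2/2t}\exp\big(sd_{jk}-\tfrac12ptd_{jk}^2\big)^p=e^{-(s-ptd_{jk})^2/2t}.
\]
Replacing $s$ by $pts$ and taking $t=(p\varepsilon)^{-2}$ turns the average into $\int\|K_s\|_q^p\,ds$.
\end{proof}

\begin{Corollary}\label{line}
Let $X$ be a $\sigma$-finite measure space, and let $K:\R^2\to\mathbb B^2[L^2(X)]$ be bounded, measurable and compactly supported. Put $b_s(t)=K(t+s,t)$. The operator with kernel $K$ in $L^2(\R;L^2(X))$ satisfies
\[
\|K\|_q\le B_p\Big(\int_\R\|b_s\|^p_{L^q(\R;\mathbb B^q)}\,ds\Big)^{1/p}.
\]
\end{Corollary}

\begin{proof}
The operator is $\int\lambda(u)M_{b_u}du$, so interpolation gives the inequality with constant $1$. Apply Proposition \ref{localisation} with $\phi$ equal to the real coordinate on the support of $K$. Then $K_s=\int\gamma_\varepsilon(u-s)\lambda(u)M_{b_u}du$. Compare it with $K_s'=\lambda(\gamma_\varepsilon(\cdot-s))M_{b_s}$. By \eqref{kss}, $\|K'_s\|_q\le B_p\|b_s\|_{L^q(\R;\mathbb B^q)}$. The inequality with constant $1$ gives
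\[
\int\|K_s-K_s'\|_q^p\,ds\le\iint\gamma_\varepsilon(u-s)^p\,\|b_u-b_s\|^p_{L^q(\R;\mathbb B^q)}\,du\,ds .
\]
This tends to $0$ with $\varepsilon$, by continuity of translations in $L^p(\R;L^q(\R;\mathbb B^q))$.
\end{proof}

\subsection{The Schr\"odinger representation}

For a bounded compactly supported Borel function $k$ on $\G\times\G$, set
\[
\Sch(k):=\int_\G\lambda(g)M_{k(g,\cdot)}\,dg,\qquad
\|k\|_{p,q}:=\Big(\int_\G\|k(g,\cdot)\|^p_{L^q(d_r)}\,dg\Big)^{1/p}.
\]
The kernel of $\Sch(k)$ is $k(yx^{-1},x)\Delta(x)^{-1}$. So $\Sch$ extends to a unitary map from $L^2(dg\,d_rx)$ onto $\mathbb B^2[L^2(\G)]$. Let $C_p(\G)$ be the best constant in
\[
\|\Sch(k)\|_q\le C_p(\G)\|k\|_{p,q}.
\]
By truncation, this inequality holds for all $k\in L^2(dg\,d_rx)$. Interpolation gives $C_p(\G)\le1$, an estimate in the spirit of Russo \cite{Ru}. The next result is an analogue for $C_p$ of the subgroup and extension principles used for $A_p$ in \cite{WY1}.

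\begin{Proposition}\label{permanence}
\begin{enumerate}
\item If $\sH$ is a closed subgroup of $\G$, then $C_p(\G)\le C_p(\sH)$.
\item If $\sN$ is the kernel of a continuous surjective homomorphism $\G\to\R$, then $C_p(\G)\le B_p\,C_p(\sN)$.
\end{enumerate}
Consequently, $C_p(\G)\le B_p^r$ if $\G$ contains a flag of length $r$.
\end{Proposition}

\begin{proof}
1. In the coordinates \eqref{coset}, put
\[
k_{\omega,\omega'}(h,h')=k\big(h\sigma(\omega),\sigma(\omega)^{-1}h'\sigma(\omega')\big),\qquad A(\omega,\omega')=\Sch_\sH(k_{\omega,\omega'}).
\]
Then
\[
\Sch(k)=\int_\Omega\Big(\int^\oplus_\Omega A(\omega,\omega')\,d\omega'\Big)\lambda(\sigma(\omega))\,d\omega .
\]
We regard the right side as a linear function of the field $A$. Its operator norm is at most $\int{\rm ess\,sup}_{\omega'}\|A(\omega,\omega')\|\,d\omega$.

Let $w_{\omega,\omega'}(h')=\Delta_\sH(h')\Delta_\G(\sigma(\omega)^{-1}h'\sigma(\omega'))^{-1}$. For fixed $\omega$, the substitution $x=\sigma(\omega)^{-1}h'\sigma(\omega')$ gives
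\begin{equation}\label{jac}
d_rx=w_{\omega,\omega'}(h')\,d_rh'\,d\omega'.
\end{equation}
Hence $\|\Sch(k)\|_2^2=\iint\|AM_w^{1/2}\|_2^2\,d\omega'd\omega$. The variables $\omega,\omega',h'$ may be confined to compact sets, on which $w^{\pm1}$ is bounded. Weighted interpolation yields
\[
\|\Sch(k)\|_q\le\|AM_w^{1/q}\|_{L^p_\omega L^q_{\omega'}\mathbb B^q}\le C_p(\sH)\,\big\|k_{\omega,\omega'}w^{1/q}\big\|_{L^p_\omega L^q_{\omega'}L^p_hL^q(d_rh')} .
\]
Since $p\le q$, Minkowski's inequality lets us move $L^q_{\omega'}$ inside $L^p_h$. By \eqref{coset} and \eqref{jac}, the resulting norm is $\|k\|_{p,q}$.

\medskip
2. Take a locally bounded Borel section $\sigma:\R\to\G$, and normalise the measures so that $dx=dt\,dm$ for $x=\sigma(t)m$, $m\in\sN$. Write $\Delta_t=\Delta(\sigma(t))$. We have $\Delta|_\sN=\Delta_\sN$. As $\R$ is unimodular, Weil's formula also gives
\begin{equation}\label{fibre}
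\int_\sN F\big(\sigma(t+s)h\sigma(t)^{-1}\big)\,dh=\Delta_t\int_\sN F(\sigma(s)h)\,dh .
\end{equation}
In $L^2(\R;L^2(\sN))$, the operator $\Sch(k)$ has the kernel $K(t+s,t)=\Sch_\sN(k_{s,t})$, where
\[
k_{s,t}(h,m)=\Delta_t^{-1}k\big(\sigma(t+s)h\sigma(t)^{-1},\sigma(t)m\big).
\]
By \eqref{fibre} and the identity $\Delta_t^{-1+1/p}=\Delta_t^{-1/q}$,
\[
\|K(t+s,t)\|_q\le C_p(\sN)\Big(\int_\sN\Big(\int_\sN|k(\sigma(s)h,\sigma(t)m)|^q\,\Delta_t^{-1}d_rm\Big)^{p/q}dh\Big)^{1/p}.
\]
Insert this in Corollary \ref{line} and use Minkowski's inequality to move $L^q_t$ inside $L^p_h$. Since $\Delta_t^{-1}d_rm\,dt=d_rx$, we obtain $\|\Sch(k)\|_q\le B_pC_p(\sN)\|k\|_{p,q}$.

\medskip
For a flag, the two statements give $C_p(\sH_j)\le B_pC_p(\ker\chi_j)\le B_pC_p(\sH_{j-1})$. Together with $C_p(\sH_0)\le1$, this proves the last assertion.
\end{proof}

\subsection{Convolution operators}

We need a converse to \eqref{kss}. It is a form of the familiar transference by F{\o}lner sets; compare \cite{CS}.

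\begin{Lemma}\label{transfer}
Let $\sH$ be a closed subgroup of $\G$ and $f$ a bounded compactly supported Borel function on $\G$. Let $U\subset\sH$ be a compact set supporting all the functions $f_\omega(h)=f(h\sigma(\omega))$. For a compact set $F\subset\sH$ of positive measure, put $b_F=|F|^{-1/q}1_F\Delta_\sH^{1/q}$, so that $\|b_F\|_{L^q(d_r)}=1$. Then
\[
\|f\|_\Fq\le\Big(\frac{|UF|}{|F|}\Big)^{\frac12-\frac1q}\Big(\int_\Omega\|\lambda_\sH(f_\omega)M_{b_F}\|_q^p\,d\omega\Big)^{1/p}.
\]
\end{Lemma}

\begin{proof}
For a Hilbert--Schmidt operator $T=\Sch_\sH(k):L^2(F)\to L^2(\sH)$, define
\[
(ET)(h)=\int_F1_{UF}(hx)k(h,x)\,dx .
\]
The Cauchy--Schwarz inequality gives $\|ET\|_2\le|F|^{1/2}\|TM_{\Delta_\sH}^{1/2}\|_2$. For $u,v\in L^2(\sH)$, left invariance gives
\[
\<\lambda_\sH(ET)u,v\>=\int_\sH\big\<T[1_F\,u(\cdot\,z)],\,1_{UF}\,v(\cdot\,z)\big\>\,dz .
\]
Hence $\|\lambda_\sH(ET)\|\le|F|^{1/2}|UF|^{1/2}\|T\|$.

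To a field $(T_\omega)$ associate the function $\widetilde f(h\sigma(\omega))=(ET_\omega)(h)$ on $\G$. By \eqref{coset},
\[
\|\lambda(\widetilde f)\|\le\int_\Omega\|\lambda_\sH(ET_\omega)\|\,d\omega,\qquad\|\widetilde f\|_2^2=\int_\Omega\|ET_\omega\|_2^2\,d\omega .
\]
Weighted interpolation now gives
\[
\|\widetilde f\|_\Fq\le|F|^{\frac12}|UF|^{\frac12-\frac1q}\Big(\int_\Omega\|T_\omega M_{\Delta_\sH}^{1/q}\|_q^p\,d\omega\Big)^{1/p}.
\]
For $T_\omega=\lambda_\sH(f_\omega)M_{1_F}$ we have $\widetilde f=|F|f$, and the lemma follows.
\end{proof}

\begin{Corollary}\label{amenable}
If $\sH$ is a closed amenable subgroup of $\G$, then $A_p(\G)\le C_p(\sH)$.
\end{Corollary}

\begin{proof}
We have $\|\lambda_\sH(f_\omega)M_{b_F}\|_q\le C_p(\sH)\|f_\omega\|_p$. By Leptin's characterisation of amenability \cite{Pa}, for each $\eta>0$ there is a compact $F$ with $0<|UF|\le(1+\eta)|F|$. Apply Lemma \ref{transfer} and \eqref{coset}.
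\end{proof}

\section{Concentration near a compact subgroup}\label{lower}

The lower bounds come from a blow-up argument. Such arguments appear in \cite{CMMP} near the unit, and in \cite{WY1,WY2} near compact subgroups.

Let $\sK$ be a compact subgroup with ${\sf C}\subset\sK\subset\G_1$. The space $X=\G_1/\sK$ is a manifold, of some dimension $m$, with base point $o$. Give it a $\G_1$-invariant Riemannian metric, and normalise the Haar measure so that $g\mapsto go$ sends it to the Riemannian volume. For a radial function $0\le\varphi\in\mathcal C_{\rm c}(\R^m)$, viewed as a function of the radius, put
\[
\varphi_\varepsilon(g)=\varepsilon^{-m}\varphi\big(\dist(go,o)/\varepsilon\big)\quad(g\in\G_1),
\]
and extend it by zero. This function is $\sK$-bi-invariant and invariant under inversion. Also $\varepsilon^{m/q}\|\varphi_\varepsilon\|_p\to\|\varphi\|_p$ as $\varepsilon\to0$.

\begin{Lemma}\label{blowup}
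If $b\in L^q(\G,d_r)$ is left $\sK$-invariant, then
\[
\lim_{\varepsilon\to0}\varepsilon^{m/q}\|\lambda(\varphi_\varepsilon)M_b\|_q=\|\widehat\varphi\|_q\,\|b\|_{L^q(d_r)} .
\]
In particular, $\liminf_{\varepsilon\to0}\|\varphi_\varepsilon\|_\Fq/\|\varphi_\varepsilon\|_p\ge\|\widehat\varphi\|_q/\|\varphi\|_p$ if $\varphi\ne0$.
\end{Lemma}

\begin{proof}
The phase of $b$ plays no role. By \eqref{kss} and density, we may assume $0\le b\in\mathcal C_{\rm c}(\G)$. The operators $T=\lambda(\varphi_\varepsilon)M_b$ are then uniformly bounded.

Fix $j\ge1$. The supports of $\varphi_\varepsilon$ shrink to $\sK$, on which $\Delta=1$, and $b$ is uniformly continuous and left $\sK$-invariant. As $\varphi_\varepsilon\ge0$, the alternating product $\cdots TT^*T$ with $j$ factors is $\Sch(k_j)$ with
\[
k_j(g,x)=\varphi_\varepsilon^{*j}(g)\big(b(x)^j+o(1)\big).
\]
The error is uniform, and it vanishes for $x$ outside a fixed compact set. Moreover, with $z_0=o$ and $z_j=go$,
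\[
\varphi_\varepsilon^{*j}(g)=\int_{X^{j-1}}\prod_{i=1}^j\varepsilon^{-m}\varphi\big(\dist(z_{i-1},z_i)/\varepsilon\big)\,dz_1\cdots dz_{j-1}.
\]
Normal coordinates at $o$, dilated by $1/\varepsilon$, show that $\varepsilon^m\|\varphi_\varepsilon^{*j}\|_2^2\to\|\varphi^{*j}\|_2^2$. Therefore
\[
\varepsilon^m\Tr(T^*T)^j=\varepsilon^m\|\Sch(k_j)\|_2^2\longrightarrow\int_{\R^m}\int_\G|\widehat\varphi(\xi)b(x)|^{2j}\,d_rx\,d\xi .
\]
Write $t^{q/2}=t\cdot t^{q/2-1}$, and approximate the second factor by polynomials, uniformly on a bounded interval. The case $j=1$ controls the error, so the same limit holds with $q/2$ in place of $j$. The last assertion follows from \eqref{kss}.
\end{proof}

\begin{Lemma}\label{wignerlow}
Let $\G$ be admissible and $r>0$ small. Put $u_\varepsilon(g)=\exp(-\pi\dist(go,o)^2/\varepsilon^2)$ if $g\in\G_1$ and $\dist(go,o)<r$, and $u_\varepsilon(g)=0$ otherwise. Then
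\[
\liminf_{\varepsilon\to0}\|\W^\tau_{u_\varepsilon,u_\varepsilon}\|_{\mathscr B^{q,q}}/\|u_\varepsilon\|_2^2\ge(2/q)^{m/q}.
\]
\end{Lemma}

\begin{proof}
Approximate $e^{-2\pi|\cdot|^2}$ in $L^p(\R^m)$ by functions $\varphi$ as above. Lemma \ref{blowup} and $A_p(\G)\le1$ give
\[
\liminf_{\varepsilon\to0}\varepsilon^{-m/p}\|u_\varepsilon^2\|_\Fq\ge B_p^m(2p)^{-m/2p}.
\]
Fix $w\in\R^m$, and choose $x,x'\in\G_1$ with $x^{-1}o=\exp_o(\varepsilon w)$ and $x'^{-1}o=\exp_o(\varepsilon w/2)$. The functions
\[
y\mapsto u_\varepsilon(y)u_\varepsilon(yx^{-1})\qquad\text{and}\qquad y\mapsto e^{-\pi|w|^2/2}u_\varepsilon(yx'^{-1})^2
\]
depend only on $y^{-1}o=\exp_o(\varepsilon\zeta)$. By dominated convergence, both tend in $L^p(d\zeta)$ to
\[
e^{-\pi|\zeta|^2-\pi|\zeta-w|^2}=e^{-\pi|w|^2/2}e^{-2\pi|\zeta-w/2|^2}.
\]
Their difference therefore has $\Fq$-norm $o(\varepsilon^{m/p})$. Right translations preserve this norm on admissible groups, so
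\[
\liminf_{\varepsilon\to0}\varepsilon^{-m/p}\|\W^\tau_{u_\varepsilon,u_\varepsilon}(\cdot,x)\|_{\mathscr B^q}\ge e^{-\pi|w|^2/2}B_p^m(2p)^{-m/2p}.
\]
The norm on the left depends on $x$ only through $x^{-1}o$. Fatou's lemma in $w$ gives
\[
\liminf_{\varepsilon\to0}\varepsilon^{-m}\|\W^\tau_{u_\varepsilon,u_\varepsilon}\|_{\mathscr B^{q,q}}\ge(2/q)^{m/2q}B_p^m(2p)^{-m/2p}=2^{-m/2}(2/q)^{m/q}.
\]
It remains to note that $\varepsilon^{-m}\|u_\varepsilon\|_2^2\to2^{-m/2}$.
\end{proof}

\section{The sharp constants}

We now combine Sections \ref{upper} and \ref{lower}. Write $n=n(\G)$ and $t=t(\G)$. Let $\sK$ be the preimage in $\G_1$ of a maximal compact subgroup of ${\sf L}$, so that $m=n$.

\subsection{The Fourier transform}

\begin{Theorem}\label{fourier}
For every second countable locally compact group and every $1<p<2$,
\[
B_p^n\le A_p(\G)\le B_p^{n-t}\qquad\text{and}\qquad B_p^n\le C_p(\G)\le B_p^{n-t}.
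\]
In particular, $A_p(\G)=C_p(\G)=B_p^n$ if $t=0$.
\end{Theorem}

\begin{proof}
Let $\sH$ be the subgroup in Lemma \ref{flag}. By Proposition \ref{permanence} and Corollary \ref{amenable}, both constants are at most $C_p(\sH)\le B_p^{n-t}$. By Lemma \ref{blowup}, both are at least $\|\widehat\varphi\|_q/\|\varphi\|_p$. This ratio tends to $B_p^n$ as $\varphi$ tends to a Gaussian in $L^p(\R^n)$.
\end{proof}

\subsection{Quantization and the Fourier--Wigner transform}

For fixed $1<a,b,c<\infty$ with $1/a+1/b=1+1/c$, let $Y(\G)$ be the best constant in Young's inequality $\|f*(g\Delta^{1/a'})\|_c\le Y(\G)\|f\|_a\|g\|_b$. We use three known facts:
\begin{itemize}
\item $Y(\R)=B_aB_b/B_c$ \cite{Be};
\item $Y(\G)\le Y(\sH)\le1$ for closed subgroups $\sH$ \cite[Th.~1.2]{Sa};
\item $Y(\G)\le Y(\sN)Y(\G/\sN)$ for closed normal subgroups $\sN$ \cite[Prop.~2.2]{CMMP}.
\end{itemize}
Applied along the flag of Lemma \ref{flag}, they give $Y(\G)\le Y(\R)^{n-t}$.

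\begin{Theorem}\label{main}
Let $\G$ be admissible, $\tau:\G\to\G$ measurable and $1<p<2$. Then
\[
B_p^{2n}\le\|\Po^\tau\|_{p\to q}\le B_p^{2(n-t)},\qquad
(2/q)^{n/q}\le\|\W^\tau\|_{2,2\to q}\le(2/q)^{(n-t)/q}.
\]
If the semisimple part of $\G$ has finite centre or has no Hermitian factor of tube type, then $t=0$, and the inequalities
\[
\|\Po^\tau(\mathfrak a)\|_q\le B_p^{2n}\|\mathfrak a\|_{\mathscr B^{p,p}(\widehat\Gamma)},\qquad
\|\W^\tau_{u,v}\|_{\mathscr B^{q,q}(\widehat\Gamma)}\le(2/q)^{n/q}\|u\|_2\|v\|_2
\]
hold with optimal constants.
\end{Theorem}

\begin{proof}
The second assertion follows from the first and Example \ref{examples}. We may take $\tau(x)=x$.

\medskip
1. Let $\mathfrak a\in\mathscr B^{p,p}\cap\mathscr B^{2,2}$ and $h_x=\mathscr F^{-1}[\mathfrak a(\cdot,x)]$. Formula \eqref{defW} and Plancherel's theorem give
\[
[\Po^\tau(\mathfrak a)u](z)=\int_\G h_x(zx^{-1})u(zx^{-1})\,dx .
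\]
The inversion $Ju(z)=u(z^{-1})$ is unitary, and
\begin{equation}\label{posch}
J\,\Po^\tau(\mathfrak a)J=\Sch(k),\qquad k(g,z)=h_{g^{-1}}(z^{-1}).
\end{equation}
By \eqref{dual}, $\|k\|_{p,q}\le A_p(\G)\|\mathfrak a\|_{\mathscr B^{p,p}}$. Thus
\begin{equation}\label{poup}
\|\Po^\tau\|_{p\to q}\le C_p(\G)A_p(\G),
\end{equation}
and Theorem \ref{fourier} gives the upper bound.

\medskip
2. Let $0<\theta<B_p^n$. By Lemma \ref{blowup} there is a $\sK$-bi-invariant $f\in\mathcal C_{\rm c}(\G)$ with $\|f\|_p=1$ and $\|f\|_\Fq>\theta$. By duality there is $h\in L^2(\G)$ with $\|\widehat h\|_{\mathscr B^p}\le1$ and $|\<h,f\>|>\theta$. Averaging $h$ over right translations by $\sK$ preserves both properties. So we may assume that $Jh$ is left $\sK$-invariant. Also $\theta<\|h\|_q<\infty$.

Take $\mathfrak a(\xi,x)=\widehat h(\xi)\varphi_\varepsilon(x)$. The operator \eqref{posch} is then $\lambda(\varphi_\varepsilon)M_{Jh}$, and Lemma \ref{blowup} gives
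\[
\|\Po^\tau\|_{p\to q}\ge\theta\,\|\widehat\varphi\|_q/\|\varphi\|_p .
\]
Let $\theta$ tend to $B_p^n$ and $\varphi$ to a Gaussian.

\medskip
3. For the Fourier--Wigner transform we follow Lieb's argument \cite{Li}. By \eqref{defW},
\[
\|\W^\tau_{u,v}(\cdot,x)\|_{\mathscr B^q}\le A_p(\G)\big(|Ju|^p*|v|^p\big)(x)^{1/p}.
\]
Young's inequality with $a=b=2/p$ and $c=q/p$ gives
\begin{equation}\label{wup}
\|\W^\tau\|_{2,2\to q}\le A_p(\G)Y(\G)^{1/p}.
\end{equation}
For these exponents $Y(\R)=2^{p-1}p^{-p/2}(p-1)^{(p-1)/2}$, so $B_pY(\R)^{1/p}=(2/q)^{1/q}$. This proves the upper bound. The lower bound is Lemma \ref{wignerlow}.
\end{proof}

The next statement, and no other in this paper, uses the recent theorem of Wu and Yang \cite[Th.~1.1]{WY2} that $Y(\G)=Y(\R)^{n(\G)}$ for every second countable group.

\begin{Corollary}\label{even}
If $q$ is an even integer, then every admissible group satisfies $\|\Po^\tau\|_{p\to q}=B_p^{2n}$ and $\|\W^\tau\|_{2,2\to q}=(2/q)^{n/q}$.
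\end{Corollary}

\begin{proof}
We argue as in \cite{KR}. Let $q=2j$. On iterating the theorem of Wu and Yang the constants telescope, and
\[
\|f_1*\dots*f_j\|_2\le B_p^{jn}\prod_i\|f_i\|_p .
\]
Since $\|f\|_\Fq^j=\|f*f^**f*\cdots\|_2$ with $j$ factors, we get $A_p(\G)\le B_p^n$.

Next let $T=\Sch(k)$ and $\kappa(g)=\|k(g,\cdot)\|_q$. Write the alternating product $TT^*T\cdots$ with $j$ factors as $\Sch(k_j)$. The inequalities of Minkowski and H\"older give $\|k_j(g,\cdot)\|_2\le(\kappa*J\kappa*\kappa*\cdots)(g)$. Hence $\|T\|_q^j=\|k_j\|_2\le B_p^{jn}\|\kappa\|_p^j$, so $C_p(\G)\le B_p^n$. Now use \eqref{poup}, \eqref{wup} and the lower bounds of Theorem \ref{main}.
\end{proof}

\begin{Remark}\label{open}
One expects the lower bounds in Theorems \ref{fourier} and \ref{main} to be the exact values in all cases. We have not proved this when $t>0$ and $q$ is not even. The basic remaining case is the universal cover of ${\rm SL}_2(\R)$, which has $n=3$ but no flag of length $3$. The loss is limited: $t\le h$, the number $h$ is at most the number of Hermitian factors, and each of these contributes at least $2$ to $\dim{\sf A}\sN_{\sf Q}$. So $n-t\ge2n/3$. In particular, the constant $1$ in \eqref{old} is optimal only when $n=0$, that is, when $\G$ has a compact open subgroup.
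\end{Remark}

\section{The local constants of Lie groups}

For functions of small support no structural assumption is needed. Let $\G$ be any Lie group of dimension $d$. Fix a Euclidean norm on its Lie algebra and put $V_\delta=\exp\{|X|\le\delta\}$. Normalise the Haar measure so that its density in exponential coordinates is $1$ at the origin.

The proof below is an induction on scales, modelled on the one used for Young's inequality in \cite{BBBCF}. That argument relies on positivity. Here the passage to a smaller scale is provided by Proposition \ref{localisation}.

\begin{Theorem}\label{local}
Let $1<p<2$. There are $c,\delta_*>0$ such that, for $\delta<\delta_*$ and all $f\in L^p(\G)$ supported in $V_\delta$,
\[
\|f\|_\Fq\le\big(B_p^d+c\,\delta^{1/4}\big)\|f\|_p .
\]
The best constant for such functions therefore tends to $B_p^d$ as $\delta\to0$.
\end{Theorem}

\begin{proof}
The best constant is at least $B_p^d$ by \cite[Th.~1.3]{CMMP}, or by Lemma \ref{blowup} with $\sK$ trivial. For the upper bound we may assume that $f$ is smooth. Let $\nabla$ be the left-invariant gradient. The letter $c$ denotes constants depending only on $\G$, the norm and $p$.

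\medskip
1. {\it The scales.} Put $F=V_{\delta^{3/4}}$, $\delta'=\delta^{5/4}$ and $\varepsilon=\delta^{3/2}$. The Baker--Campbell--Hausdorff formula gives
\begin{equation}\label{bch}
|\log(gx)-\log x-\log g|\le c_0\delta^{7/4}\qquad(g\in V_{3\delta},\ x\in F).
\end{equation}
In particular $|V_{3\delta}F|\le(1+c\delta^{1/4})|F|$. Let $b=b_F$. By \eqref{kss} and Lemma \ref{transfer} with $\sH=\G$, every bounded $\psi$ supported in $V_{3\delta}$ satisfies
\begin{equation}\label{twosided}
\|\lambda(\psi)M_b\|_q\le\|\psi\|_\Fq\le(1+c\delta^{1/4})\|\lambda(\psi)M_b\|_q .
\end{equation}
Fix a smooth function $0\le\chi\le1$ that equals $1$ for $|X|\le1/8$ and $0$ for $|X|\ge1/4$. Set $w(X)=\gamma_\varepsilon(X)\chi(X/\delta')$ and
\[
\rho(X)=\sup_{|X'|\le c_0\delta^{7/4}}\big(|\gamma_\varepsilon(X+X')-w(X)|+|w(X+X')-w(X)|\big).
\]
Since $\delta^{7/4}/\varepsilon=\varepsilon/\delta'=\delta^{1/4}$, rescaling by $\varepsilon$ shows that
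\begin{equation}\label{window}
\|w\|_p\le1,\qquad\|\nabla w\|_p\le c/\varepsilon,\qquad\|\rho\|_p\le c\delta^{1/4}.
\end{equation}
Put $w_s(g)=w(\log g-s)$ for $|s|\le2\delta$, and $w_s=0$ otherwise. On $V_\delta$ we have $w_s=w(\log(\cdot)-s)$ for all $s$. For small $\delta$, the support of $w_s$ lies in $V_{3\delta}\cap\exp(s)V_{\delta'}$.

\medskip
2. {\it Passing to a smaller scale.} Let $f$ be supported in $V_\delta$. Apply Proposition \ref{localisation} to $K=\lambda(f)M_b$, with $\phi=\log$ near the unit. Then $K_s=\Sch(k_s)$, where
\[
k_s(g,x)=f(g)b(x)\gamma_\varepsilon(\log(gx)-\log x-s).
\]
By \eqref{bch} and $C_p(\G)\le1$,
\[
\|K_s-\lambda(fw_s)M_b\|_q\le\|f\,\rho(\log(\cdot)-s)\|_p .
\]
The $L^p(ds)$-norm of the right side is $\|\rho\|_p\|f\|_p$. Note also that $\int\|fw_s\|_\Fq^p\,ds\le\int\|fw_s\|_p^p\,ds\le\|f\|_p^p$. With \eqref{twosided} and \eqref{window}, this gives
\begin{equation}\label{step}
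\|f\|_\Fq\le\Big(\int\|fw_s\|_\Fq^p\,ds\Big)^{1/p}+c\delta^{1/4}\|f\|_p .
\end{equation}

3. {\it Slowly varying functions.} For $|s|\le2\delta$, let $S_s$ be the operator with kernel
\[
w(\log y-\log x-s)\,b(x)\Delta(x)^{-1}.
\]
This kernel vanishes unless $yx^{-1}\in V_{3\delta}$. So, as in Step 2, $\|S_s-\lambda(w_s)M_b\|_q\le c\delta^{1/4}$. In exponential coordinates, $S_s$ is multiplication by $b$ followed by Euclidean convolution with $w(\cdot-s)$, up to multiplication on both sides by functions of the form $1+O(\delta^{3/4})$. Inequality \eqref{kss} on $\R^d$ and Beckner's theorem give $\|S_s\|_q\le(1+c\delta^{3/4})B_p^d$. By \eqref{twosided},
\[
\|w_s\|_\Fq\le B_p^d+c\delta^{1/4}.
\]
Now $\|fw_s\|_\Fq\le|f(\exp s)|\,\|w_s\|_\Fq+\|(f-f(\exp s))w_s\|_p$. The last term has $L^p(ds)$-norm at most $c\varepsilon\|\nabla f\|_p$, because $\int|X|^pw(X)^p\,dX\le c\varepsilon^p$. So \eqref{step} yields
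\begin{equation}\label{base}
\|f\|_\Fq\le(B_p^d+c\delta^{1/4})\|f\|_p+c_1\delta^{3/2}\|\nabla f\|_p .
\end{equation}

4. {\it Iteration.} For $\eta>0$, let $\Lambda(\delta,\eta)\in[0,1]$ be the least non-negative constant such that
\[
\|f\|_\Fq\le\Lambda(\delta,\eta)\|f\|_p+\eta\|\nabla f\|_p
\]
for all smooth $f$ supported in $V_\delta$. All three norms are left-invariant, so this inequality at the scale $\delta'$ applies to each $fw_s$. By \eqref{window},
\[
\Big(\int\|\nabla(fw_s)\|_p^p\,ds\Big)^{1/p}\le\|\nabla f\|_p+c\delta^{-3/2}\|f\|_p .
\]
Hence \eqref{step} implies
\[
\Lambda(\delta,\eta)\le\Lambda(\delta^{5/4},\eta)+c\delta^{1/4}+c\eta\delta^{-3/2}.
\]
Let $\delta_j=\delta^{(5/4)^j}$ and $\eta_N=c_1\delta_N^{3/2}$. By \eqref{base}, $\Lambda(\delta_N,\eta_N)\le B_p^d+c\delta_N^{1/4}$. Iterating $N$ times gives
\[
\Lambda(\delta,\eta_N)\le B_p^d+c\sum_{j\le N}\delta_j^{1/4}+c\eta_N\sum_{j<N}\delta_j^{-3/2}\le B_p^d+c'\delta^{1/4}+c'\delta_{N-1}^{3/8},
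\]
with $c'$ independent of $N$ and $\delta$. Fix $f$ and let $N\to\infty$. Since $\eta_N\to0$, the theorem follows.
\end{proof}

\begin{Corollary}\label{locallieb}
Let $\G$ be an admissible Lie group of dimension $d$. The supremum of $\|\W^\tau_{u,v}\|_{\mathscr B^{q,q}}$ over unit vectors $u,v\in L^2(\G)$ supported in $V_\delta$ tends to $(2/q)^{d/q}$ as $\delta\to0$.
\end{Corollary}

\begin{proof}
By \cite[Cor.~2.4]{BBBCF}, the best Young constant for functions supported in $V_\delta$ tends to $Y(\R)^d$. Repeat part 3 of the proof of Theorem \ref{main}, using this fact and Theorem \ref{local}. The lower bound is Lemma \ref{wignerlow} with $\sK$ trivial.
\end{proof}

\end{document}
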